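\documentclass[12pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}

\title{Anderson Transition for Dirichlet-Constrained Operators and
Reflection Quantum Walks:\\ Extended States at Every Disorder and the
High-Degree Mobility Edge}
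\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spectral type of the random operator, and of the reflection
quantum walk, generated by independent Dirichlet vectors on the
\(d\)-regular tree. For every \(d\geq3\) and every Dirichlet parameter
\(\alpha>0\), both phases occur. Almost surely, the spectrum \([-1,1]\) is
purely absolutely continuous near \(0\) and pure point near \(\pm1\).

At high degree we locate the transition. For fixed \(\alpha\), the two
phases are separated by a window that shrinks, as \(d\to\infty\), to the
energies \(\pm\Gamma(\alpha+\frac12)^2/(\Gamma(\alpha)\Gamma(\alpha+1))\).
These are \(\pm2/\pi\) for real Haar reflections and \(\pm\pi/4\) for
complex ones.

The delocalization argument needs no small parameter. It also shows that
the regular tree with independent, identically distributed nonzero hopping
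amplitudes has absolutely continuous spectrum on an interval around zero,
whatever their law. On trees, this confirms the prediction of Economou and
Antoniou that off-diagonal disorder alone cannot localize all states.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper asks when disorder in the hopping amplitudes traps a quantum
particle on a tree. Our main example is the model of Nagata and Suzuki
\cite{NS}. Let \(\mathbb T_d\) be the \(d\)-regular tree, \(d\geq3\). Give
the vertices independent vectors
\[
 X_v=(X_{v,u})_{u\sim v}\sim\operatorname{Dirichlet}(\alpha,\ldots,\alpha),
 \qquad\alpha>0,
\]
and let \(T\) be the operator whose nonzero entries are
\[
 T_{v,u}=\sqrt{X_{v,u}X_{u,v}},\qquad u\sim v.
\]
Small \(\alpha\) means strong disorder. The operator \(T\) is the
discriminant of a quantum walk \(U\) on the directed edges. One step of
\(U\) applies at each vertex the reflection \(2q_vq_v^*-I\), where
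\(|q_{v,u}|^2=X_{v,u}\), and then reverses every edge. The values
\(\alpha=\frac12\) and \(\alpha=1\) correspond to uniformly distributed
real and complex unit vectors \(q_v\).

Nagata and Suzuki proved that \(T\) has spectrum \([-1,1]\) almost surely,
and they classified the high-degree limits of its averaged spectral
measure. They left open the spectral type, which decides whether the walk
stays near its starting point or escapes. For general \(d\) and \(\alpha\),
the model is close neither to the free operator nor to a decoupled one.

\paragraph{Main results.}
All spectral statements concern the infinite tree and hold almost surely.

\smallskip
\noindent\textit{Every degree and every disorder: both phases.}
For all \(d\geq3\) and \(\alpha>0\) there are \(0<E_0<E_1<1\) such that
\(T\) has purely absolutely continuous spectrum in \(|E|<E_0\) and dense
pure point spectrum in \(E_1<|E|\leq1\) (Theorem~\ref{thm:transition}).
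Accordingly, \(U\) has absolutely continuous arcs around \(\pm i\) and pure
point arcs around \(\pm1\) (Corollary~\ref{cor:walk}).

\smallskip
\noindent\textit{High degree: an explicit mobility edge.}
Put
\begin{equation}\label{eq:Estar}
 E_*(\alpha)=\frac{\Gamma(\alpha+\frac12)^2}{\Gamma(\alpha)\Gamma(\alpha+1)}
 \in(0,1).
\end{equation}
For fixed \(\alpha,\varepsilon>0\) and all large \(d\), the spectrum is
purely absolutely continuous in \(|E|\leq E_*-\varepsilon\) and pure point
in \(|E|\geq E_*+\varepsilon\) (Theorem~\ref{thm:edge}). The semicircle
law found in \cite{NS} has width of order \(d^{-1/2}\). The extended states
therefore reach far beyond the energies that carry almost all the spectral
mass.

\smallskip
\noindent\textit{Arbitrary off-diagonal disorder.}
Give the edges of \(\mathbb T_d\) independent nonzero hopping amplitudes
with a common law. Then the absolutely continuous spectrum contains an
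interval around zero. No moment, regularity, or smallness assumption is
made. The spectrum there is purely absolutely continuous if the modulus of
the amplitude has a density, or is bounded away from zero and infinity
(Theorem~\ref{thm:hopping}).

\smallskip
The proofs start from two energies at which the tree recursion has a
positive solution. At \(E=0\) the Green functions are purely imaginary, and
we show that they do not degenerate. We then show that every non-real
solution of the recursion is isolated, which carries the conclusion to an
interval. At \(E=1\) the recursion describes the escape probabilities of a
classical random walk, and these verify a finite-volume localization
criterion. At high degree, a first-moment count of resonances matches a
fractional-moment bound.

\paragraph{Related work.}
The recursion goes back to Abou-Chacra, Anderson, and Thouless \cite{AAT}.
Absolutely continuous spectrum at weak disorder was proved by Klein
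\cite{Klein}; see \cite{ASW,FHS,JL26} for other proofs, \cite{KLW} for
weakly random hopping, and \cite{Bor,ArB} for nearly regular random trees.
Aizenman and Warzel \cite{AW} discovered delocalization through rare
resonances. For random potentials, their criterion led to the location of
the transition at weak disorder \cite{DS} and at high degree
\cite{Bapst,AL}. A strong enough regular potential localizes all states
\cite{AM}. Hamza and Joye \cite{HJ} found both spectral types, in different
perturbative regimes, for quantum walks with random phases.

Economou and Antoniou \cite{EA,AE} predicted that purely off-diagonal
disorder leaves the band centre extended; see \cite{WS} for early numerical
evidence. The closest rigorous results that we know are delocalization at
small energy for L\'evy matrices \cite{BG,ABL}, where the weights have a
stable law, and the analysis of the averaged spectral measure of
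Galton--Watson trees at zero energy \cite{CS}. Some restriction on
vanishing amplitudes is necessary, since slightly supercritical percolation
has no absolutely continuous spectrum \cite{BO}.

Several tools are borrowed. Inverting a linearized recursion is Klein's
strategy at the disorder-free fixed point. Hyperbolic geometry was brought
to the problem in \cite{FHS}. Testing laws against bounded holomorphic
functions amounts to the Cauchy projection used in \cite{DS}, and endogeny
is a notion from \cite{AB}. Our spectral criteria adapt those of Simon and
Wolff \cite{SW} and of Jak\v si\'c and Last \cite{JL00}. We use fractional
moments as in \cite{AM,Aiz}, and continuity in the spectral parameter as in
\cite{ABL,AL}. Proposition~\ref{prop:resonance} rests on the resonance
mechanism of \cite{AW}.

Section~\ref{sec:model} sets up the recursion and the spectral criteria.
Section~\ref{sec:ac} treats the band centre, Section~\ref{sec:pp} the
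spectral edges, and Section~\ref{sec:high} high degree.
Section~\ref{sec:conclusion} lists what remains open.

\paragraph{Notation.}
Throughout, \(K=d-1\), \(\C_+\) is the open upper half-plane, and
\(z=E+i\eta\). The spectral measure at a vertex \(v\) is \(\rho_v\), its
Stieltjes transform is \(G_v\), and \(o\) is a fixed vertex. The letter
\(\gamma\), with any indices, denotes independent
\(\operatorname{Gamma}(\alpha,1)\) variables. Constants \(c,C>0\) may change
from line to line. The space of bounded holomorphic functions on \(\C_+\)
is \(H^\infty\).

\section{Model, tree recursion, and spectral criteria}\label{sec:model}

\subsection{A common model}

Give each vertex a mark \((V_v,X_v)\in\R\times(0,\infty)^d\) and each edge
a mark \(w_e\in(0,\infty)\), all independent. The vertex marks have a common
law, invariant under permutations of the coordinates of \(X_v\), and the
edge marks have a common law. We call this pair of laws \(\cL\) and use the
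weak topology on such pairs. Set
\[
 H_{v,v}=V_v,\qquad H_{v,u}=\sqrt{w_{vu}X_{v,u}X_{u,v}}\quad(u\sim v).
\]
The \emph{Dirichlet model} \(H=T\) has \(V=0\) and \(w=1\). The
\emph{hopping model} has \(V=0\) and \(X_{v,u}=1\). Phases on a tree can be
gauged away, so this covers complex amplitudes \(t_e\), with
\(w_e=|t_e|^2\). When \(V=0\), bipartiteness makes all spectral statements
symmetric under \(E\mapsto-E\).

Entries on vertex-disjoint edges are independent. Counting paths shows
that, for large \(M\), the edges with \(H_{v,u}>M\) form only finite
clusters. Thus \(H\) is a bounded perturbation of a direct sum of finite
matrices, and is essentially self-adjoint on finitely supported vectors.

Delete an edge \(\{x,p\}\), and let \(\Gamma_{x\to p}(z)\) be the Green
function at \(x\) of the branch containing \(x\). As in
\cite[Appendix~A]{NS}, we use the \emph{message}
\(m_{x\to p}=w_{xp}X_{x,p}\Gamma_{x\to p}\). The Schur complement formula
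gives
\begin{equation}\label{eq:rec}
 m=-\frac{wX_0}{z-V+\sum_{j=1}^KX_jm_j},\qquad
 G_o=-\frac1{z-V+\sum_{j=1}^dX_jm_j}.
\end{equation}
In each formula the \(m_j\) are independent copies of \(m\), independent of
the displayed marks. Let \(Q_{z,\cL}\) be the law of \(m(z)\), regarded as a
measure on the compact space \(\C_+\cup\R\cup\{\infty\}\). It is continuous
in \((z,\cL)\) for \(z\in\C_+\). Indeed, under a Skorokhod coupling of the
marks the operators converge on a common core, hence in the strong
resolvent sense.

Iterating \eqref{eq:rec} expresses \(m\) through the marks in generations
\(0,\ldots,n-1\) and \(K^n\) \emph{inputs} in generation \(n\). As a
function of the input at one vertex \(x\), the output is a M\"obius map
\(\Phi_x\). It is the composition of \(n\) one-step maps along the path to
\(x\), each involving \(K-1\) \emph{side values}. If the inputs are
independent with a law preserved by the recursion, then the one-step maps
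are independent, identically distributed, and independent of the input at
\(x\).

Define the deterministic set
\[
 \cA(\cL)=\{E\in\R:\ Q_{z_k,\cL}\Rightarrow Q\text{ for some }z_k\to E
 \text{ in }\C_+\text{ and some }Q\text{ with }Q(\C_+)=1\}.
\]
Call \(E\) \emph{typical} if, almost surely, \(m(E)=m(E+i0)\) and
\(G_o(E+i0)\) exist and are finite, and \(m(E)\notin\{0,-E\}\). Almost every
\(E\) is typical, by Fubini's theorem and the boundary theory of Herglotz
functions. At a typical energy, \(m(E)\) is real exactly when all the
\(m_j(E)\) are. The probability \(q\) of this event satisfies \(q=q^K\), as
in \cite[Lemma~4.1]{AW}. Therefore
\begin{equation}\label{eq:real}
 E\text{ typical and }E\notin\cA\quad\Longrightarrow\quad
 m(E)\in\R\text{ almost surely}.
\end{equation}

In the Dirichlet model, write \(X_{v,u}=\gamma_{v,u}/\sum_{u'}\gamma_{v,u'}\),
and put \(\beta=z+m\) and \(F=-m\). Then \eqref{eq:rec} becomes
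\begin{equation}\label{eq:beta}
 \beta=\psi_z(\zeta):=z-\frac1{z+\zeta},\qquad
 \zeta=\frac1{\gamma_0}\sum_{j=1}^K\gamma_j\beta_j,\qquad
 G_o=-\frac{\sum_{j=1}^d\gamma_j}{\sum_{j=1}^d\gamma_j\beta_j}.
\end{equation}
In these variables a one-step map is
\begin{equation}\label{eq:step}
 \varphi(b)=\psi_z\Bigl(\frac{\gamma^+b+R}{\gamma^-}\Bigr),\qquad
 R=\sum_{j=2}^K\gamma_j\beta_j .
\end{equation}

\subsection{Spectral averaging}

There is no random potential to average over, so we average over the edge
weights.

\begin{lemma}[Conditional averaging]\label{lem:average}
Consider the Dirichlet model, or a hopping model in which \(w\) has a
density. Let \(\cF\) be generated by all marks except those of \(o\), of its
neighbors, and of the edges at \(o\). If \(N\subset\R\) is an
\(\cF\)-measurable random set of Lebesgue measure zero, then
\(\rho_o(N\setminus\{0,\pm1\})=0\) almost surely.
\end{lemma}

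\begin{proof}
For \(f,g\in\C_+\) and \(M\geq1\),
\begin{equation}\label{eq:average}
 \int_{1/M}^M\Imag\frac{-1}{g+tf}\dd t\leq\frac{4M^2}{|f|}.
\end{equation}
To see this, put \(y=\Imag(g+f)\) and \(t_0=-\Real(g/f)\). Then
\(\Imag(g+tf)\leq My\) and \(|g+tf|\geq\max(y/M,|f||t-t_0|)\).

Let \(E\) range over a compact subset of \(\R\setminus\{0,\pm1\}\), and let
\(0<\eta\leq1\). In the Dirichlet model, let \(\Omega_M\) be the event that
the Gamma variables at \(o\) and its neighbors lie in \([1/M,M]\). Fix
\(u\sim o\). We claim that on \(\Omega_M\), for a small \(c>0\),
\begin{equation}\label{eq:twosite}
 \Imag G_o\leq C+C\sum_{v\in\{o,u\}}\sum_{j\sim v}
 \1_{\{|\beta_{j\to v}|\geq c\}}\Imag G_v .
\end{equation}
Only the case where \(|\beta_{j\to o}|<c\) for all \(j\sim o\) needs proof.
Then
\[
 \Gamma_{o\to u}=-\Bigl(X_{o,u}z+\sum_{j\neq u}X_{o,j}\beta_{j\to o}\Bigr)^{-1}
\]
is bounded. Since \(\beta_{u\to o}\) is small and \(\psi_z(0)=z-1/z\) is
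not, some \(j\sim u\) has \(|\beta_{j\to u}|\geq c\). If \(T_{o\to u}\) is
the branch operator, then
\[
 (T-z)^{-1}\delta_o=(T_{o\to u}-z)^{-1}\delta_o
 -T_{o,u}\Gamma_{o\to u}(T-z)^{-1}\delta_u .
\]
Taking squared norms and multiplying by \(\eta\) gives
\(\Imag G_o\leq C+C\Imag G_u\). This proves \eqref{eq:twosite}.

The value \(\beta_{j\to v}\) does not depend on the mark at \(v\). Integrate
each term of \eqref{eq:twosite} over \(\gamma_{v,j}\), using
\eqref{eq:beta} and \eqref{eq:average}. We obtain
\(\E[\1_{\Omega_M}\Imag G_o\mid\cF]\leq C\). Thus
\(\E[\1_{\Omega_M}\rho_o\mid\cF]\) is absolutely continuous away from
\(\{0,\pm1\}\). Let \(M\to\infty\).

In the hopping model, let \(\Omega_M\) require that each \(w_{oj}\) lies in
\([1/M,M]\), at a point where the density is at most \(M\). The function
\(G_o=-(z+\sum_jw_{oj}\Gamma_{j\to o})^{-1}\) is bounded unless some
\(|\Gamma_{j\to o}|\geq c\), and we integrate over that \(w_{oj}\).
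\end{proof}

\begin{proposition}[Spectral criteria]\label{prop:criteria}
In the setting of Lemma~\ref{lem:average}, let \(J\subset\R\) be a Borel set.
\begin{enumerate}
\item[(i)] If \(m(E)\in\C_+\) almost surely for almost every \(E\in J\),
then \(H\) almost surely has no singular spectrum in
\(J\setminus\{0,\pm1\}\).
\item[(ii)] If \(\liminf_{\eta\downarrow0}\eta^{-1}\Imag m(E+i\eta)<\infty\)
almost surely for almost every \(E\in J\), then \(H\) almost surely has only
pure point spectrum in \(J\).
\end{enumerate}
\end{proposition}

\begin{proof}
By homogeneity it suffices to treat \(\rho_o\). Let \(N\) be the set of
\(E\in J\) at which the stated property fails for some message sent toward
\(o\) from distance two. This set is \(\cF\)-measurable and almost surely
Lebesgue-null. By Lemma~\ref{lem:average} we need only consider
\(J\setminus N\).

In case (i), \eqref{eq:rec} shows that \(G_o(E+i0)\) is finite on
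\(J\setminus N\). The singular part of \(\rho_o\) does not charge such a set.

In case (ii), call a Herglotz function \(h\) \emph{regular} at \(E\) if
\(\eta^{-1}\Imag h(E+i\eta)\) stays bounded as \(\eta\downarrow0\). This
quotient is monotone in \(\eta\). A regular function satisfies
\(h(E+i\eta)=h(E)+i\eta h'+o(\eta)\), with \(h(E)\) real and \(h'>0\). Call
\(h\) \emph{polar} at \(E\) if its measure has an atom there. The functions
that are regular or polar at \(E\) form a class that contains \(z\) and is
closed under sums, positive multiples, and \(h\mapsto-1/h\). Hence \(G_o\)
is regular or polar at every \(E\in J\setminus N\). The regular points are
\(\rho_o\)-null, and the polar points are countable.
\end{proof}

\section{Extended states at the band centre}\label{sec:ac}

\subsection{Non-real fixed points are isolated}

Fix \(\cL\) and a real energy \(E\). Write the recursion as
\begin{equation}\label{eq:AB}
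 m=-\Bigl(B+\sum_{j=1}^KA_jm_j\Bigr)^{-1},\qquad
 B=\frac{E-V}{wX_0}\in\R,\quad A_j=\frac{X_j}{wX_0}>0 .
\end{equation}
A \emph{non-real fixed point} is a probability law \(Q\) on \(\C_+\) that
is preserved by \eqref{eq:AB}. Fix one, and let \(\varphi\) be the random
map \(m_1\mapsto m\), with independent side values of law \(Q\).

Since \(K\geq2\), the denominator has imaginary part at least
\(A_2\Imag m_2>0\). So \(\varphi(\C_+)\) is bounded, and \(\varphi\) maps
bounded sets to relatively compact subsets of \(\C_+\). For independent
copies \(\varphi_1,\varphi_2\), it follows that
\begin{equation}\label{eq:compact}
 \varphi_1\circ\varphi_2(\C_+)\text{ is almost surely relatively compact in }
 \C_+.
\end{equation}
Differentiating \eqref{eq:AB} gives
\begin{equation}\label{eq:current}
 \frac{\Imag m_1}{\Imag m}\,\varphi'(m_1)=p_1\frac{m^2}{|m|^2},\qquad
 p_j=\frac{A_j\Imag m_j}{\sum_iA_i\Imag m_i}\in(0,1),\qquad\sum_jp_j=1 .
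\end{equation}

\begin{lemma}[Invertibility of the linearization]\label{lem:linear}
Let \(Lf=K\,\E[f\circ\varphi]\). Then \(I-L\) is invertible on
\(H^\infty/\C\).
\end{lemma}

\begin{proof}
Restrict the expectation defining \(L^2\) to the event that
\(\varphi_1\circ\varphi_2(\C_+)\) lies in a given compact set. By Montel's
theorem this gives a compact operator. By \eqref{eq:compact}, such operators
approximate \(L^2\) in norm. Thus \(L^2\) is compact, and by the Fredholm
alternative it suffices to prove injectivity.

Suppose that \(f-Lf\) is constant and \(f\) is not. Let \(k\geq1\) be the
least integer for which \(f^{(k)}\) does not vanish \(Q\)-almost everywhere.
The function \(h(a)=(\Imag a)^kf^{(k)}(a)\) is bounded, by Cauchy's
estimate. Differentiate \(k\) times and evaluate at \(m_1\). Since \(m\) has
law \(Q\), the terms containing lower derivatives of \(f\) vanish, and
\[
 h(m_1)=K\,\E\bigl[p_1^k\,(m/|m|)^{2k}\,h(m)\bigm|m_1\bigr].
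\]
By exchangeability,
\[
 \E|h(m_1)|\leq\E\Bigl[\sum_jp_j^k\,|h(m)|\Bigr]\leq\E|h(m)| .
\]
The two ends are equal and positive. Hence \(k=1\), and the conditional
triangle inequality is an equality. The same holds with any \(m_j\) in place
of \(m_1\). So, almost surely on \(\{h(m)\neq0\}\), every \(h(m_j)\) is
nonzero and has the argument of \(m^2h(m)\).

It follows that \(Q(h\neq0)\leq Q(h\neq0)^K\), so \(Q(h\neq0)=1\). The
independent variables \(h(m_1)\) and \(h(m_2)\) then have the same argument,
which must be deterministic. This is also the argument of \(h(m)\). Thus
\(m^2>0\), contradicting \(m\in\C_+\).
\end{proof}

\begin{lemma}[Endogeny]\label{lem:endogeny}
Let \(m^{(n)}\) be the output of the depth-\(n\) recursion with independent
inputs of law \(Q\). For \(f\in H^\infty\), as \(n\to\infty\) through even
integers,
\[
 \E\bigl|f(m^{(n)})-\E[f(m^{(n)})\mid\mathrm{marks}]\bigr|^2\longrightarrow0 .
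\]
\end{lemma}

\begin{proof}
Put \(\Phi_n=\varphi_1\circ\cdots\circ\varphi_n\). Let
\(\Phi^\#(a)=|\Phi'(a)|\Imag a/\Imag\Phi(a)\) denote the hyperbolic
derivative, and let \(r_n=\sup\Phi_n^\#\). For \(n\geq2\), by
\eqref{eq:compact}, suitable disc coordinates in the source and target turn
\(\Phi_n\) into \(\xi\mapsto r_n\xi\), with \(r_n<1\). This has two
consequences. First, \(f\) oscillates by at most \(4r_n\|f\|_\infty\) on the
image. Second, \(\Phi_n^\#=r_n(1-|\xi|^2)/(1-|r_n\xi|^2)\), so
\(\log\Phi_n^\#\) is Lipschitz for the hyperbolic metric, with a universal
constant. By the first fact and the Efron--Stein inequality, it suffices to
show that \(u_n=K^n\E r_n^2\to0\).

For an input vertex \(x\), let \(P_x=\Phi_x^\#(m_x)\). By
\eqref{eq:current}, \(\sum_xP_x=1\). Choose \(q\geq1\) with
\(K^2\E r_2^q<1\). Hyperbolic derivatives multiply, so
\[
 \E\sum_xP_x^2\leq\E\max_xP_x\leq(K^n\E r_n^q)^{1/q}
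 \leq(K^2\E r_2^q)^{n/(2q)}\longrightarrow0 .
\]
Choose a compact set \(\cK\subset\C_+\), with \(Q(\cK)>0\), that contains
\(\varphi_{n+1}\circ\varphi_{n+2}(\C_+)\) with probability at least
\(1-1/(2K^2)\). On that event, the second fact gives
\[
 r_{n+2}^2\leq\sup_{\cK}(\Phi_n^\#)^2\leq C\int(\Phi_n^\#)^2\dd Q .
\]
Otherwise \(r_{n+2}\leq r_n\). Hence
\(u_{n+2}\leq\frac12u_n+C\,\E\sum_xP_x^2\), and \(u_n\to0\).
\end{proof}

\begin{proposition}[Isolation]\label{prop:isolation}
Each non-real fixed point has a weak neighborhood that contains no other.
\end{proposition}

\begin{proof}
Let \(Q'\) be a non-real fixed point and \(\sigma=Q'-Q\). Write
\(\|\sigma\|\) for the norm of \(\sigma\) as a functional on \(H^\infty\).
The unit ball of \(H^\infty\) is equicontinuous on \(\C_+\), so
\(\|\sigma\|\to0\) as \(Q'\Rightarrow Q\).

If \(g\) is bounded and holomorphic on \(\C_+^k\), integration in one
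variable at a time gives
\(|\sigma^{\otimes k}(g)|\leq\|\sigma\|^k\|g\|_\infty\). Expand
\((Q+\sigma)^{\otimes K}\) in the fixed-point equation for \(Q'\). The
linear term is \(\sigma(Lf)\), so
\[
 |\sigma(f-Lf)|\leq C\|\sigma\|^2\|f\|_\infty,\qquad f\in H^\infty .
\]
Since \(\sigma\) annihilates constants, Lemma~\ref{lem:linear} yields
\(\|\sigma\|\leq C\|\sigma\|^2\). Thus \(\|\sigma\|=0\) when \(Q'\) is close
to \(Q\).

The output of the recursion is holomorphic in each input. Consequently
\(\E[f(m^{(n)})\mid\mathrm{marks}]\) is the same for inputs of law \(Q\) and
of law \(Q'\). Lemma~\ref{lem:endogeny}, applied to both laws, shows that
\(f\) has the same distribution under \(Q\) and \(Q'\). Taking
\(f(a)=(a-i)/(a+i)\) gives \(Q=Q'\).
\end{proof}

\subsection{From one energy to an interval}

\begin{proposition}[Stability]\label{prop:stability}
Let \(E_0\in\cA(\cL_0)\). As \((z,\cL)\to(E_0,\cL_0)\) with \(z\in\C_+\),
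the law \(Q_{z,\cL}\) converges to a law carried by \(\C_+\). Moreover,
\(E\in\cA(\cL)\) for all \((E,\cL)\) near \((E_0,\cL_0)\).
\end{proposition}

\begin{proof}
Let \(Q\) be any limit of laws \(Q_{z_k,\cL_k}\), where \(\cL_k\) converges
and \(z_k\) tends to a real number. Put \(q=Q(\R\cup\{\infty\})\). Pass to a
joint limit of all the variables in \eqref{eq:rec}. If some \(m_j\) lies in
\(\C_+\), then \(m\neq\infty\); hence \(Q(\{\infty\})\leq q^K\). If in
addition no \(m_i\) is infinite, then \(m\in\C_+\). Thus
\(q\leq q^K+Kq^K\leq dq^2\), and
\begin{equation}\label{eq:gap}
 q=0\quad\text{or}\quad q\geq1/d .
\end{equation}
When \(q=0\), the law \(Q\) is a non-real fixed point for the limiting
parameters.

Let \(\mathcal C\) be the set of all limit points of \(Q_{z,\cL}\) as
\((z,\cL)\to(E_0,\cL_0)\). Take shrinking half-discs at \(E_0\) and
shrinking convex neighborhoods of \(\cL_0\). By continuity, \(\mathcal C\)
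is a decreasing intersection of compact connected sets, so it is connected.
By hypothesis it contains a law \(Q_0\) carried by \(\C_+\). The condition
\(q<1/d\) is open. By \eqref{eq:gap} and Proposition~\ref{prop:isolation},
\(Q_0\) is isolated in \(\mathcal C\). Therefore \(\mathcal C=\{Q_0\}\).

In particular, some compact subset of \(\C_+\) has \(Q_{z,\cL}\)-mass at
least \(1-1/(2d)\) for all \((z,\cL)\) near \((E_0,\cL_0)\). The second
assertion now follows from \eqref{eq:gap}.
\end{proof}

\begin{corollary}[The absolutely continuous phase]\label{cor:ac}
The set \(\cA\) is open. Almost surely, the density of the absolutely
continuous part of each \(\rho_v\) is positive almost everywhere on \(\cA\)
and zero almost everywhere off \(\cA\). The spectrum in \(\cA\) is almost
surely purely absolutely continuous in the Dirichlet model. The same holds
in a hopping model if \(w\) has a density or takes values in a compact
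subset of \((0,\infty)\).
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:stability}, \(\cA\) is open and \(m(E)\in\C_+\)
almost surely for typical \(E\in\cA\). With \eqref{eq:rec} and
\eqref{eq:real}, this gives the statement about densities. For fixed
\(E\in\cA\), the variables \(G_v(E+i\eta)\) are tight as \(\eta\downarrow0\),
so \(\rho_v(\{E\})=0\) almost surely. Proposition~\ref{prop:criteria}(i) now
gives purity in the first two cases.

In the last case, let \(J\subset\cA\) be a compact interval, let \(E\in J\)
and \(0<\eta\leq1\), and put \(Y=1/\Imag m\). For each \(\eta\) this variable
is bounded. Write \(m_{jk}\) for the messages that feed \(m_j\). Since
\(|m_j|^2/\Imag m_j=w_j/(\eta+\sum_k\Imag m_{jk})\),
\[
 Y=\frac{|z+\sum_jm_j|^2}{w(\eta+\sum_j\Imag m_j)}
 \leq C\min(Y_1,Y_2)+C\sum_j\min(Y_{j1},Y_{j2}).
\]
Hence \(\E Y^2\leq CM^2+C\,\Pp(Y>M)\,\E Y^2\) for every \(M\). By
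Proposition~\ref{prop:stability} and compactness, \(\Pp(Y>M)\to0\) as
\(M\to\infty\), uniformly in \(z\). Thus \(\E|G_v|^2\leq\E Y^2\leq C\).
Fatou's lemma gives \(\liminf_{\eta\downarrow0}\int_J|G_v|^2\dd E<\infty\)
almost surely. By weak compactness in \(L^2\), \(\rho_v\) has a density in
the interior of \(J\), as in \cite{Klein}.
\end{proof}

\subsection{Zero energy}

It remains to find one point of \(\cA\). On the imaginary axis, the only
danger is that the messages split between \(0\) and \(\infty\). We exclude
this by showing that such a splitting is unstable.

\begin{proposition}[Nondegeneracy at zero]\label{prop:zero}
In every Dirichlet model and every hopping model, \(0\in\cA\).
\end{proposition}

\begin{proof}
For constant hopping, \(m(i0)=i\sqrt{w/K}\). We may therefore assume that
\(r=wX_0/X_1\) is not constant. By bipartiteness \(m(i\eta)=iy\) with
\(y>0\), and
\begin{equation}\label{eq:positive}
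 y=\frac{wX_0}{\eta+\sum_{j=1}^KX_jy_j}.
\end{equation}
Let \(\nu_\eta\) be the law of \(y\). Let \(\eta\downarrow0\) along a
sequence for which \(\nu_\eta\Rightarrow\nu\) on \([0,\infty]\). Put
\(a=\nu(\{\infty\})\) and \(b=\nu(\{0\})\). The right side of
\eqref{eq:positive} is continuous on \([0,\infty]^K\), so
\[
 a=b^K,\qquad1-b=(1-a)^K .
\]
If \(b=0\) we are done. Suppose that \(b>0\). Since \(a+b\leq1\), we have
\(0<a<b<1\), and the two equations give
\(\log a\,\log(1-a)=\log b\,\log(1-b)\). The function
\(\log x\,\log(1-x)\) is symmetric about \(\frac12\). It is strictly
increasing on \((0,\frac12)\), because \((1-x)\log(1-x)-x\log x\) is strictly
concave there and vanishes at both ends. Hence \(a+b=1\). So \(\nu\) is
carried by \(\{0,\infty\}\) and \(b+b^K=1\). As
\((K/(K+1))^K>1/e>1/(K+1)\), we have \(b<K/(K+1)\). Therefore
\[
 \lambda:=Kb^{K-1}=K(1-b)/b>1 .
\]

Let \(I=(1/M,M)\), with \(M\) large. Then \(\nu_\eta(I)\to0\). We claim that
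\(\nu_\eta(I)>0\) for small \(\eta\). Freeze all marks at one point of their
support. Then \eqref{eq:positive}, with equal inputs, is a M\"obius map
whose positive fixed point attracts all of \([0,\infty]\). This point has a
limit in \((0,\infty)\) as \(\eta\downarrow0\), so it lies in \(I\). By
monotonicity, the output of a sufficiently deep recursion lies in \(I\) for
all inputs. This persists when the finitely many marks are slightly changed,
which proves the claim.

Now take the recursion to an even depth \(n\), and fix an input vertex
\(x\). In the limit \(\eta\downarrow0\), all side values along its path
vanish with probability \(b^{(K-1)n}\), independently of the marks on the
path. On this event \(\Phi_x(y)\to ye^Z\), locally uniformly on
\((0,\infty)\), where
\[
 Z=\log r_1-\log r_2+\cdots-\log r_n
\]
and the \(r_i\) are independent copies of \(r\). The variable \(Z\) is
symmetric, and \(\Pp(Z>0)\geq\frac12\Pp(r_1>r_2)>0\). Choose \(n\), and then
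\(M\), so that \(\lambda^n\Pp(0<Z<\log M)>1\). From any \(y\in[1/M,M]\), the
point \(ye^Z\) lies in \(I\) with probability at least \(\Pp(0<Z<\log M)\).
Thus
\begin{equation}\label{eq:unstable}
 \liminf_{\eta\downarrow0}K^n\inf_{y\in I}\Pp(\Phi_x(y)\in I)>1 .
\end{equation}
Consider the event that the output lies in \(I\) and that the input at \(x\)
is the only input in \(I\). These events are disjoint for different \(x\),
so
\[
 \nu_\eta(I)\geq K^n\nu_\eta(I)
 \Bigl(\inf_{y\in I}\Pp(\Phi_x(y)\in I)-K^n\nu_\eta(I)\Bigr).
\]
Dividing by \(\nu_\eta(I)\) contradicts \eqref{eq:unstable}.
\end{proof}

\begin{theorem}[Extended states for arbitrary hopping disorder]
\label{thm:hopping}
Consider the hopping model with \(d\geq3\) and any law of \(w\) on
\((0,\infty)\). There is \(E_0>0\) such that, almost surely, every
\(\rho_v\) has an absolutely continuous part with positive density almost
everywhere in \((-E_0,E_0)\). If \(w\) has a density, or takes values in a
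compact subset of \((0,\infty)\), the spectrum in this interval is purely
absolutely continuous. The first assertion remains true after adding
\(\lambda V\), for any independent, identically distributed real potential
\(V\) and all sufficiently small \(|\lambda|\).
\end{theorem}

\begin{proof}
Combine Propositions~\ref{prop:zero} and \ref{prop:stability} with
Corollary~\ref{cor:ac}.
\end{proof}

\section{Localization and the transition at fixed degree}\label{sec:pp}

From now on we treat the Dirichlet model, in the variables \eqref{eq:beta}.

\subsection{A finite-volume criterion}

For \(x,y\in\C\), not both zero, put
\[
 D(x,y)=\frac{|x-y|}{|x|+|y|},\qquad\kappa(x,y)=\frac{|x|+|y|}{|x+y|}.
\]
The relative distance \(D\) is a metric \cite{Bar}, bounded by one. We have
\(\kappa(x,y)\leq1+2/\bigl|\log|x/y|\bigr|\), and the density of
\(\log\gamma\) is at most \(\alpha^\alpha e^{-\alpha}/\Gamma(\alpha)\).
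Hence, for \(0<s<1\),
\begin{equation}\label{eq:kappa}
 \sup_{x,y}\E\,\kappa(\gamma x,y)^s\leq C,\qquad\E|F(z)|^s\leq C|z|^{-s}.
\end{equation}
The second bound follows from \(|F|\leq\kappa(z,\zeta)/|z|\). The constant
depends only on \(s\) and \(\alpha\), and is uniform for \(\alpha\leq1\).

For a M\"obius map \(\Phi(x)=(a_{11}x+a_{12})/(a_{21}x+a_{22})\), define
\[
 \delta(\Phi)=\frac{|a_{11}a_{22}-a_{12}a_{21}|}{|a_{11}a_{22}|+|a_{12}a_{21}|}
 =D(\Phi(0),\Phi(\infty)).
\]
This number does not change when the argument of \(\Phi\) is rescaled.

\begin{lemma}[Averaged contraction]\label{lem:mobius}
For \(0<s<\frac12\) there is \(C_*=C_*(s,\alpha)\), uniform for
\(\alpha\leq1\), such that for all \(\Phi\) and all \(x,y\neq0\),
\[
 \E\,D(\Phi(\gamma x),\Phi(\gamma y))^s\leq C_*\,\delta(\Phi)^sD(x,y)^s .
\]
\end{lemma}

\begin{proof}
The distance on the left equals
\[
 \frac{|a_{11}a_{22}-a_{12}a_{21}|\,\gamma|x-y|}
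 {|a_{11}\gamma x+a_{12}||a_{21}\gamma y+a_{22}|
  +|a_{11}\gamma y+a_{12}||a_{21}\gamma x+a_{22}|}.
\]
Let \(\bar\kappa\) be the largest value of \(\kappa\) among the four sums in
the denominator. The denominator is at least
\(\bar\kappa^{-2}(|a_{11}a_{22}|+|a_{12}a_{21}|)\gamma(|x|+|y|)\). Now
\(\E\bar\kappa^{2s}\leq C\) by \eqref{eq:kappa}.
\end{proof}

Fix \(s<\frac12\) and \(n\). We compare two spectral parameters in the same
environment, through
\[
 \Delta(z,z')=\E\,D(\beta(z),\beta(z'))^s .
\]
Here \(z\) and \(z'\) are any parameters at which \(\beta\) is finite and
nonzero and satisfies \eqref{eq:beta}. Start from the depth-\(n\) recursion
at parameter \(z\). Replace the inputs \(\beta_x(z)\) by \(\beta_x(z')\), one
at a time in a fixed order. Then replace \(z\) by \(z'\) at the interior
vertices. All intermediate values are almost surely finite and nonzero,
because the Gamma variables have no atoms.

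Let \(\Phi_x\) be the map in force when the input at \(x\) is replaced. That
input is first multiplied by a Gamma variable that occurs nowhere else, and
it is independent of \(\Phi_x\). So Lemma~\ref{lem:mobius} and the triangle
inequality give
\begin{equation}\label{eq:compare}
 \Delta(z,z')\leq\Lambda_n(z,z')\Delta(z,z')+e_n(z,z'),\qquad
 \Lambda_n(z,z')=C_*\sum_x\E\,\delta(\Phi_x)^s .
\end{equation}
The term \(e_n\) is the expected value of \(D^s\) between the outputs at
parameters \(z\) and \(z'\), both computed from the inputs \(\beta_x(z')\).

\begin{lemma}[Finite-volume criterion]\label{lem:finite}
Let \(J\subset(0,1)\) be an interval. Suppose that
\(\limsup_{\eta\downarrow0}\Lambda_n(z,\bar z)<1\) for every \(E\in J\).
Then \(T\) almost surely has only pure point spectrum in \(J\).
\end{lemma}

\begin{proof}
Fix \(E\in J\). Since \(E\neq0,\pm1\), for small \(\eta\),
\[
 D(\psi_z(\zeta),\psi_{\bar z}(\zeta))
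 \leq2\eta\,\frac{|z+\zeta|+|\bar z+\zeta|^{-1}}{|z^2-1+z\zeta|}
 \leq C\eta\,\kappa(z^2-1,z\zeta)\,\kappa(\bar z,\zeta).
\]
Change the parameter at one interior vertex at a time. Apply
Lemma~\ref{lem:mobius}, with \(\delta\leq1\), to the path above the vertex.
Then apply Cauchy--Schwarz and \eqref{eq:kappa} to the variable \(\gamma_0\)
of the vertex. This gives \(e_n(z,\bar z)\leq C\eta^s\). By
\eqref{eq:compare},
\[
 \E\bigl(\Imag\beta(z)/|\beta(z)|\bigr)^s=\Delta(z,\bar z)\leq C\eta^s .
\]
At typical \(E\), Fatou's lemma verifies the hypothesis of
Proposition~\ref{prop:criteria}(ii).
\end{proof}

\subsection{The spectral edge}

Consider the classical walk with transition probabilities \(X_{v,u}\). A
closed walk has the same weight for this kernel as for \(T\). For real
\(z>1\), the Neumann series therefore identifies \(F_{x\to p}(z)\) with the
quenched mean of \(z^{-\tau}\), where \(\tau\) is the time needed to reach
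\(p\) from \(x\). As \(z\downarrow1\), \(\beta(z)\) decreases to the escape
probability \(\beta(1)\in[0,1]\).

The walk is transient for every \(\alpha\); compare \cite{LP}. We need a
quantitative form. For \(z>1\) we have \(\beta\geq z-1\) and
\(1/\beta\leq1+1/\zeta\). For small \(\theta>0\), convexity of
\(x^{-\theta}\) gives
\[
 \E\beta^{-\theta}\leq1+K^{-\theta}\,\E\gamma^\theta\,\E\gamma^{-\theta}\,
 \E\beta^{-\theta}.
\]
The coefficient is \(1-\theta\log K+O(\theta^2)<1\). Letting
\(z\downarrow1\), we obtain
\begin{equation}\label{eq:negative}
 \E\beta(1)^{-\theta}<\infty\qquad\text{for small }\theta>0 .
\end{equation}

\begin{lemma}[Decay at the edge]\label{lem:edge}
Let \(\Phi_n=\varphi_1\circ\cdots\circ\varphi_n\), where the \(\varphi_i\)
are independent copies of \eqref{eq:step} at \(z=1\). For some
\(s<\frac12\), we have \(K^n\E\,\delta(\Phi_n)^s\to0\).
\end{lemma}

\begin{proof}
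Write \(\beta=\beta(1)\). The map \(\varphi_i\) has matrix
\[
 \begin{pmatrix}\gamma_i^+&R_i\\\gamma_i^+&R_i+\gamma_i^-\end{pmatrix}.
\]
Let \((a_{jk})\) be the product of the first \(n\) matrices and
\((a'_{jk})\) that of the first \(n-1\). Then
\[
 \delta(\Phi_n)\leq u_+u_-,\qquad
 u_+=\frac{\prod_i\gamma_i^+}{a_{11}},\qquad
 u_-=\frac{\prod_i\gamma_i^-}{a_{22}} .
\]
These factors are probabilities of crossing the path in the two directions.
We bound the mean of the first, and then gain from a drift.

Feed an independent copy of \(\beta\) into \(\Phi_{n-1}\). At each vertex of
the path, take the share of the path's term in \(\sum_j\gamma_j\beta_j\).
The product of these shares is
\[
 \frac{\beta\prod_{i<n}\gamma_i^+}{a'_{11}\beta+a'_{12}}\geq\beta u_+ ,
\]
since \(a_{11}=\gamma_n^+(a'_{11}+a'_{12})\). These products sum to one over
the \(K^{n-1}\) paths. Hence
\begin{equation}\label{eq:uplus}
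 K^n\E u_+\leq C .
\end{equation}

For \(b\in[0,1]\), set \(h(b)=\E[\beta/(\beta+b-b\beta)]\), which lies in
\([\E\beta,1]\). With \(\beta\) independent of \(\varphi\), direct
substitution gives
\[
 g(\theta,b):=K\,\E\Bigl[(1-\varphi(b))\,h(\varphi(b))
 \Bigl(\frac{\gamma^+}{\gamma^-}\Bigr)^\theta\Bigr]
 =K\,\E\Bigl[\frac{\gamma^-\beta}{\gamma^-\beta+R+\gamma^+b}
 \Bigl(\frac{\gamma^+}{\gamma^-}\Bigr)^\theta\Bigr].
\]
The sum \(W=\gamma^-\beta+R\) has \(K\) exchangeable terms, and
\(W/(W+\gamma^+)\) has the law of \(\beta\). Thus
\(g(0,b)=\E[W/(W+\gamma^+b)]=h(b)\). The fraction
\(\gamma^-\beta/(W+\gamma^+b)\) is strictly increasing in \(\gamma^-\) and
nonincreasing in \(\gamma^+\). Exchanging these two variables shows that
\(\partial_\theta g(0,b)<0\). This derivative is continuous on \([0,1]\),
and \(\partial_\theta^2g\) is bounded for \(0\leq\theta\leq\alpha/2\). So
for every small \(\theta>0\) there is \(\lambda<1\) with
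\begin{equation}\label{eq:drift}
 g(\theta,b)\leq\lambda h(b),\qquad b\in[0,1].
\end{equation}

Put \(b_{n+1}=0\) and \(b_i=\varphi_i(b_{i+1})\). Then
\(u_-=\prod_{i\leq n}(1-b_i)\) and \(a_{22}=a_{12}/b_1\). Also
\(a_{12}\leq(R_n+\gamma_n^-)a_{11}/\gamma_n^+\). Therefore
\[
 \frac{u_+}{u_-}\leq\frac1{b_1(1-b_n)}\prod_{i<n}\frac{\gamma_i^+}{\gamma_i^-},
 \qquad
 u_+^\theta u_-^{1-\theta}\leq
 \Bigl(\frac{\gamma_1^+}{\gamma_1^-}+\frac{\gamma_1^+}{R_1}\Bigr)^\theta
 \prod_{i=2}^{n-1}(1-b_i)\Bigl(\frac{\gamma_i^+}{\gamma_i^-}\Bigr)^\theta,
\]
where we used \(1/b_1\leq1+\gamma_1^-/R_1\). The first factor in the last
expression is independent of the others, and is integrable by
\eqref{eq:negative}. Insert the factor \(h(b_2)/\E\beta\geq1\) and apply
\eqref{eq:drift} for \(i=2,\ldots,n-1\) in turn. This yields
\(K^n\E[u_+^\theta u_-^{1-\theta}]\leq C\lambda^n\).

For \(t=1/(2-2\theta)\) we have
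\(\sqrt{u_+u_-}=(u_+^\theta u_-^{1-\theta})^tu_+^{1-t}\). By H\"older's
inequality and \eqref{eq:uplus},
\(K^n\E\,\delta(\Phi_n)^{1/2}\leq C\lambda^{tn}\). Jensen's inequality gives
\(K^n\E\,\delta(\Phi_n)^s\leq C(K^{1-2s}\lambda^{2st})^n\), which tends to
zero for \(s\) close to \(\frac12\).
\end{proof}

\begin{theorem}[Anderson transition at every degree and disorder]
\label{thm:transition}
For every \(d\geq3\) and \(\alpha>0\) there are \(0<E_0<E_1<1\) such that,
almost surely, the spectrum of \(T\) is purely absolutely continuous in
\((-E_0,E_0)\) and pure point, with dense eigenvalues, in
\(\{E_1<|E|\leq1\}\). More generally, it is purely absolutely continuous in
the deterministic open set \(\cA\) and purely singular outside it.
\end{theorem}

\begin{proof}
The statements about absolute continuity follow from
Corollary~\ref{cor:ac} and Proposition~\ref{prop:zero}. The spectrum is
\([-1,1]\) almost surely \cite{NS}, so it remains to prove that it is pure
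point near \(1\).

By Lemma~\ref{lem:edge}, we can fix \(s\) and \(n\) with
\(\Lambda_n(1,1)<\frac14\). For fixed marks, \(\delta(\Phi_x)\) is a bounded
function of the parameter and the inputs. It is continuous at parameter
\(1\) and positive inputs. If \(\Delta(z,1)\to0\), then \(\beta(z)\) and
\(\beta(\bar z)\) converge to \(\beta(1)\) in probability. Hence there is
\(\varepsilon>0\) such that
\begin{equation}\label{eq:boot}
 |z-1|\leq\varepsilon,\ \ \Delta(z,1)\leq\varepsilon
 \quad\Longrightarrow\quad
 \Lambda_n(z,1)\leq\tfrac12,\ \ \Lambda_n(z,\bar z)\leq\tfrac12 .
\end{equation}
By bounded convergence, \(e_n(z,1)\leq\varepsilon/4\) on a slit disc
\(\mathcal U=\{|z-1|<\varepsilon'\}\setminus(-\infty,1]\), for some
\(\varepsilon'\leq\varepsilon\). On \(\mathcal U\), \eqref{eq:compare} and
\eqref{eq:boot} show that \(\Delta(z,1)\leq\varepsilon\) implies
\(\Delta(z,1)\leq\varepsilon/2\). The function \(\Delta(\cdot,1)\) is
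continuous on the connected set \(\mathcal U\), and tends to zero as
\(z\downarrow1\) along the real axis. So \(\Delta(z,1)\leq\varepsilon/2\)
throughout \(\mathcal U\). By \eqref{eq:boot}, Lemma~\ref{lem:finite}
applies to \(J=(1-\varepsilon',1)\).
\end{proof}

\begin{corollary}[Transition for the quantum walk]\label{cor:walk}
For every \(d\geq3\) and \(\alpha>0\), and any choice of phases, \(U\) almost
surely has purely absolutely continuous spectrum on
\(\{e^{i\vartheta}:|\cos\vartheta|<E_0\}\) and dense pure point spectrum on
\(\{e^{i\vartheta}:|\cos\vartheta|>E_1\}\).
\end{corollary}

\begin{proof}
The discriminant of \(U\) is gauge equivalent to \(T\) \cite{NS}. Let
\(T_0\) be the restriction of \(T\) to \(\ker(T^2-I)^\perp\). By the
spectral mapping theorem of \cite{SS}, the restriction of \(U\) to
\(\ker(U^2-I)^\perp\) is unitarily equivalent to
\(e^{i\arccos T_0}\oplus e^{-i\arccos T_0}\).
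\end{proof}

\subsection{Strong and weak disorder}

The extended interval around zero never disappears, but it does shrink.

\begin{proposition}[The two disorder limits]
Fix \(d\geq3\). For small \(\alpha\), any given compact subinterval of
\((0,1)\) carries only pure point spectrum. For large \(\alpha\), any given
compact subinterval of \((-2\sqrt K/d,2\sqrt K/d)\) carries only absolutely
continuous spectrum.
\end{proposition}

\begin{proof}
As \(\alpha\downarrow0\), the density of \(\log\gamma\) tends to zero
uniformly. Take \(n=2\) and \(s=\frac14\) in Lemma~\ref{lem:finite}. In
computing \(\Phi_x(0)\) and \(\Phi_x(\infty)\), each value entering the top
vertex is either \(z\) or of the form \(\psi_z(S/\gamma)\), with \(S\neq0\)
independent of \(\gamma\). With probability tending to one, it is close to
\(z\) or to \(z-1/z\), hence of order one. With probability tending to one,
one Gamma variable at the top vertex also exceeds all the others by a
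diverging factor. Then \(\Phi_x(0)\) and \(\Phi_x(\infty)\) are both close
to \(z-1/z\) or both close to \(z\). So \(\Lambda_2(z,\bar z)\to0\),
uniformly for \(E\) in the interval and \(\eta\leq1\).

As \(\alpha\to\infty\), the marks converge to \((1/d,\ldots,1/d)\). For
these marks \(m=-1/(dz+Km)\), so \(\cA\) contains
\((-2\sqrt K/d,2\sqrt K/d)\). Apply Proposition~\ref{prop:stability} and
Corollary~\ref{cor:ac}.
\end{proof}

\section{High-degree mobility edge}\label{sec:high}

Write \(S_k=\sum_{j=1}^k\gamma_j\beta_j\), with independent copies
\(\beta_j\) of \(\beta\). The side sum \(R\) in \eqref{eq:step} has the law
of \(S_{K-1}\). Note that \eqref{eq:Estar} reads
\(E_*=(\E\sqrt\gamma)^2/\alpha\).

\subsection{A resonance inequality}

The next statement holds at every degree. Its proof uses the fact that only
boundedly many vertices of one generation can each carry a fixed fraction of
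the current.

\begin{proposition}[Necessary condition for real boundary values]
\label{prop:resonance}
If \(E\in(0,1)\setminus\cA\) is typical, then
\begin{equation}\label{eq:resonance}
 K\,\E\,\frac{\sqrt{\gamma^-\gamma^+}}{2\gamma^-+2\gamma^++|R(E)|}\leq1 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:real}, \(\beta(E)\) is real and nonzero. It takes both signs
with positive probability, because \(\psi_E(0)<0<\psi_E(\infty)\) and
\(\gamma_0\) can make \(|\zeta|\) arbitrarily small or large.

\emph{The current.} In this proof a path is numbered upward, from a vertex
\(0\) in generation \(n\) to the root \(n\), and \(\beta_{(i)}=z-F_{(i)}\)
is the value at site \(i\). The map \(F_{(i-1)}\mapsto F_{(i)}\) has the
unimodular matrix
\[
 M_i=\frac1{\sqrt{\gamma_i^-\gamma_i^+}}
 \begin{pmatrix}0&\gamma_i^-\\
 -\gamma_i^+&z(\gamma_i^-+\gamma_i^+)+R_i\end{pmatrix}.
\]
Let \(J_i(z)\) be the second entry of \(M_i\cdots M_1(F_{(0)},1)^{\mathsf T}\).
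Then \(|J_{i-1}/J_i|^2=|F_{(i)}|^2\gamma_i^+/\gamma_i^-\). Taking imaginary
parts in \eqref{eq:beta} gives
\begin{equation}\label{eq:imag}
 \Imag\beta=\eta(1+|F|^2)+|F|^2\sum_j\frac{\gamma_j}{\gamma_0}\Imag\beta_j .
\end{equation}
Put \(P=\Imag\beta_{(0)}/(|J_n|^2\Imag\beta_{(n)})\). By \eqref{eq:imag},
the values of \(P\) for the \(K^n\) paths sum to at most one. Applying
\eqref{eq:imag} also along the path, we get
\begin{equation}\label{eq:P}
 K^n\E P\leq1,\qquad
 \frac1P=1+\frac1{\Imag\beta_{(0)}}\sum_{i=1}^n
 \Bigl(\eta|J_i|^2+|J_{i-1}|^2\frac{\eta\gamma_i^-+\Imag R_i}{\gamma_i^+}\Bigr).
\end{equation}
We construct an event on which \(P\) is not exponentially small.

\emph{The path.} Let \(1/N\) be the random variable in
\eqref{eq:resonance}, and let \(Z=\E[1/N]\). Then \(N_i\geq4\), and
\(\|M_i(E)\|\leq N_i\) in the maximum norm. Tilt the law of one site,
including its side branches, by the bounded density \(1/(ZN)\). Take an
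infinite independent sequence of tilted sites. The tilted mean \(\ell\) of
\(\log N\) is finite.

There is a random real \(F_*\notin\{0,1/E\}\) such that
\(M_i\cdots M_1(F_*,1)^{\mathsf T}\), at \(z=E\), grows subexponentially. If
the Lyapunov exponent is zero, take \(F_*=1\). Otherwise, take the unique
contracting direction given by Oseledets' theorem, a priori in
\(\R\cup\{\infty\}\). The matrix \(M_1\) maps it to the corresponding
direction \(F_*'\) of the shifted sequence. So \(\gamma_1^+(E-F_*)\) is a
function of the variables other than \(\gamma_1^+\), and \(E-F_*\) has no
atom in \(\R\setminus\{0\}\). This excludes \(0\) and \(1/E\). It also
excludes \(F_*=\infty\), which would give \(F_*'=0\). Put
\(\zeta_*=1/F_*-E\neq0\).

Fix \(\varepsilon>0\). For large \(C\), the following bounds hold for all
\(i\geq1\) with tilted probability at least \(\frac12\):
\begin{gather*}
 \|M_i\cdots M_1(F_*,1)^{\mathsf T}\|\leq Ce^{\varepsilon i},\qquad
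 C^{-1}e^{(\ell-\varepsilon)i}\leq N_1\cdots N_i\leq Ce^{(\ell+\varepsilon)i},\\
 1/X_i^+\leq Ce^{\varepsilon i},\qquad|F_*|,|\zeta_*|\in[1/C,C].
\end{gather*}
Here \(X_i^+\) is the Dirichlet coordinate belonging to \(\gamma_i^+\). For
large \(n\) and any \(\eta>0\), choose \(y\geq\eta\) with
\[
 \Pp(\Imag\beta(z)>y)\leq n^{-2}\leq\Pp(\Imag\beta(z)\geq y).
\]
Require in addition that all side values at sites \(1,\ldots,n\) have
imaginary part at most \(y\). The tilted probability is still at least
\(\frac14\). Now restore the original law at sites \(1,\ldots,n\), keeping
the later sites as auxiliary randomness. The event then has probability at
least \(cZ^ne^{(\ell-\varepsilon)n}\).

\emph{The resonance.} Put \(\tau=e^{-(\ell+\varepsilon)n}\). Given the path,
impose the following conditions on the variables that feed the vertex \(0\):
\begin{gather*}
 \Imag\beta_2(z)\geq y,\qquad|\beta_2(E)|\leq n^6,\qquad
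 \gamma_2\in[n^{-6},2n^{-6}],\\
 \Bigl|\sum_{j\geq3}\gamma_j\beta_j(E)\Bigr|\leq1,\qquad
 \operatorname{sgn}(\zeta_*)\,\gamma_1\beta_1(E)\in[4,5].
\end{gather*}
By \eqref{eq:kappa}, \(\Pp(|\beta(E)|>n^6)\leq Cn^{-3}\). So these conditions
have probability at least \(cn^{-2-6\alpha}\), uniformly in \(\eta\). They
force \(\sum_j\gamma_j\beta_j(E)\) to have the sign of \(\zeta_*\) and
modulus in \([1,8]\). Consequently \(|F_{(0)}(E)-F_*|\leq\tau\) whenever
\(\gamma_0\) lies in a certain interval of length \(c\tau\), inside a fixed
compact subset of \((0,\infty)\). Impose this too.

For large \(n\), the whole event has probability at least
\(Z^ne^{-3\varepsilon n}\). On it, \(|J_i(E)|\leq Ce^{\varepsilon n}\) for
\(i\leq n\), and \(|F_{(0)}(E)|\geq c\). Keep \(n\) fixed and let
\(\eta\downarrow0\). Outside an event of vanishing probability, the same
bounds hold at \(z\), with other constants. Then
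\(\Imag\beta_{(0)}\geq cn^{-6}y\) by \eqref{eq:imag}, and
\((\eta\gamma_i^-+\Imag R_i)/\gamma_i^+\leq y/X_i^+\). The identity in
\eqref{eq:P} gives \(P\geq e^{-4\varepsilon n}\). The inequality in
\eqref{eq:P} now yields \((KZ)^ne^{-7\varepsilon n}\leq1\). Since
\(\varepsilon\) is arbitrary, \(KZ\leq1\).
\end{proof}

\subsection{Concentration of the side sums}

\begin{lemma}[Concentration and negative moments]\label{lem:side}
Fix \(\alpha,\varepsilon>0\) and \(0<\varepsilon'<\alpha\varepsilon/2\). Let
\(d\) be large, \(k\in\{K-1,K\}\), and \(z\in\C_+\) with
\(\varepsilon\leq|z|\leq2\). Put \(\cB=\{|S_k-d\alpha z|>\varepsilon'd\}\).
Then, for \(v\in\C\) and \(\frac12\leq s<1\),
\[
 \Pp(\cB)\leq Cd^{-4/5},\qquad
 \E|S_k+v|^{-s}\leq\frac{Cd^{-s/2}}{1-s},\qquad
 \E\bigl[|S_k+v|^{-s};\cB\bigr]\leq\frac{Cd^{-4/5-s/2}}{1-s},
\]
where \(C\) depends only on \(\alpha,\varepsilon,\varepsilon'\).
\end{lemma}

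\begin{proof}
Let \(M=(\E|\beta|^{-1/2})^2\), which is at most \(1/\eta\). Averaging over
angles provides \(\vartheta\) such that \(Y=M\Real(e^{i\vartheta}\beta)\)
satisfies \(\E|Y|^{-1/2}\leq C\). Then
\[
 |\E e^{it\gamma Y}|\leq\E(1+t^2Y^2)^{-\alpha/2}
 \leq\min\bigl(1-c\min(1,t^2),\ C|t|^{-\min(\alpha,1/2)}\bigr).
\]
By Fourier inversion, for large \(l\), the variable
\(\Real(e^{i\vartheta}S_l)\) has density at most \(CM/\sqrt l\). Thus
\begin{equation}\label{eq:density}
 \E|S_l+v|^{-s}\leq\frac C{1-s}\Bigl(\frac M{\sqrt l}\Bigr)^s .
\end{equation}
By \eqref{eq:beta},
\(1/|\beta|\leq\kappa(z^2-1,z\zeta)\,(1/|z|+\gamma_0/|S_K|)\). Integrate
first over \(\gamma_0\), using \eqref{eq:kappa} and H\"older's inequality,
and then use \eqref{eq:density}. This gives
\(M^{1/2}\leq C+CM^{1/2}d^{-1/4}\). So \(M\leq C\), and the second bound
follows.

Split \(S_k\) into two nearly equal halves. Say that a half with \(l\) terms
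\emph{deviates} if it differs from \(l\alpha z\) by more than
\(\varepsilon'd/3\). Let \(p\) be the largest probability of deviation among
the sizes \(l\) that occur. On \(\cB\), one half deviates. Applying
\eqref{eq:density} to the other half, we find
\begin{equation}\label{eq:halves}
 \Pp(\cB)\leq2p,\qquad
 \E\bigl[|S_k+v|^{-s};\cB\bigr]\leq\frac{Cp\,d^{-s/2}}{1-s}.
\end{equation}
Take \(\sigma=9/10\). Since \(\beta=z-F\), Chernoff's bound for
\(\sum\gamma_j\) and Markov's inequality for \((\sum\gamma_j|F_j|)^\sigma\)
give \(p\leq e^{-cd}+Cd^{1-\sigma}\E|F|^\sigma\). In
\(F=\gamma_0/(z\gamma_0+S_K)\), the denominator has modulus at least \(cd\)
unless \(\cB\) occurs or \(\gamma_0>\sqrt d\). By \eqref{eq:density} and
\eqref{eq:halves}, \(\E|F|^\sigma\leq Cd^{-\sigma}+Cp\,d^{-\sigma/2}\).
Hence \(p\leq Cd^{-4/5}+Cp\,d^{-7/20}\), so \(p\leq Cd^{-4/5}\).
\end{proof}

\subsection{Location of the transition}

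\begin{theorem}[High-degree mobility edge]\label{thm:edge}
Fix \(\alpha>0\) and \(0<\varepsilon<\min(E_*,1-E_*)\). For all sufficiently
large \(d\), almost surely, the spectrum of \(T\) is purely absolutely
continuous in \(\{|E|\leq E_*-\varepsilon\}\) and pure point in
\(\{E_*+\varepsilon\leq|E|\leq1\}\). The same holds for \(U\) at the points
\(e^{i\vartheta}\), with \(E=\cos\vartheta\).
\end{theorem}

\begin{proof}
The statement for \(U\) follows from that for \(T\), as in
Corollary~\ref{cor:walk}. We may restrict to positive energies.

\emph{Extended states at small energies.} We first show that
\eqref{eq:resonance} forces \(E\geq\varepsilon_0\) when \(d\) is large, for
some \(\varepsilon_0=\varepsilon_0(\alpha)>0\). Let
\(E\in(0,1)\setminus\cA\) be typical, and evaluate all messages at \(E\).
Constants in this step depend only on \(\alpha\). By \eqref{eq:resonance},
\begin{equation}\label{eq:small}
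 \E(1+|S_{K-1}|)^{-1}\leq C/d .
\end{equation}

We have \(\Pp(|\beta|\leq2)\geq\frac12\). Otherwise, with probability at
least \(1-e^{-cd}\), at least \(K/4\) of the \(|\beta_j|\) exceed \(2\).
Given such values, \(S_K\) has density at most \(C/\sqrt d\), by Fourier
inversion. Then \(\Pp(|F|>1)\leq C/\sqrt d\), although \(|\beta|>2\) implies
\(|F|>1\). This is a contradiction.

Hence, with probability at least \(1-e^{-cd}\), at least \(K/4\) of the
terms of \(S_K\) have modulus at most \(C\). Removing one of them changes
\(1+|S_K|\) by a bounded factor. Averaging over the removed term, we deduce
from \eqref{eq:small} that \(\E(1+|S_K|)^{-1}\leq C/d\). Since
\(\min(1,|F|)\leq3(1+\gamma_0)/(1+|S_K|)\), it follows that
\(\E\min(1,|F|)\leq C/d\).

The event that \(|F_j|\leq1\) for all \(j<K\) therefore has probability at
least \(c\). Conditionally on it, \(|S_{K-1}|\) has mean at most
\(d\alpha E+C\). By Jensen's inequality, the left side of \eqref{eq:small}
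is at least \(c/(C+d\alpha E)\). So \(E\geq\varepsilon_0\) for large \(d\).

\emph{Extended states up to \(E_*\).} By Lemma~\ref{lem:side} and Fatou's
lemma, \(R(E)/(d\alpha)\to E\) in probability as \(d\to\infty\), uniformly
over typical \(E\in[\varepsilon_0,E_*-\varepsilon]\). On this range the left
side of \eqref{eq:resonance} is at least \((1-o(1))E_*/E\), which exceeds
one for large \(d\). Together with the first step, this shows that \(\cA\)
contains almost every point of \((0,E_*-\varepsilon]\). By
Propositions~\ref{prop:stability} and \ref{prop:criteria}(i), this interval
carries no singular spectrum. There is no atom at \(0\), since \(0\in\cA\).

\emph{Localization beyond \(E_*\).} Let \(E\in[E_*+\varepsilon,1]\) and
\(0<\eta\leq1\). Take \(\varepsilon'=\alpha\varepsilon/4\) and
\[
 s=1-(\log d)^{-2},\qquad\text{so that }d^{1-s}\to1 .
\]
Let \(\Phi_n=\varphi_1\circ\cdots\circ\varphi_n\), with input
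\(b_{n+1}\in\C_+\) and \(b_i=\varphi_i(b_{i+1})\). Put
\(W_i=z\gamma_i^-+\gamma_i^+b_{i+1}+R_i\). Then \(b_i=z-\gamma_i^-/W_i\), and
\[
 |\Phi_n'(b_{n+1})|^{s/2}
 =\frac{\prod_i(\gamma_i^-\gamma_i^+)^{s/2}}{|W_1\cdots W_n|^s}.
\]
The product \(W_1\cdots W_n\) is the determinant of a tridiagonal matrix.
Its diagonal entries are \(z(\gamma_i^-+\gamma_i^+)+R_i\) for \(i<n\), and
\(W_n\). The off-diagonal entries in row \(i\) are \(\gamma_i^-\) and
\(\gamma_i^+\).

Call a site \(i<n\) \emph{good} if \(\gamma_i^\pm\leq\sqrt d\) and
\(|R_i-d\alpha z|\leq\varepsilon'd\), and \emph{bad} otherwise. Fix the set
of bad sites and condition on all the \(\gamma_i^\pm\). The determinant is
affine in each \(R_i\). Its leading coefficient is the product of the
determinants of the two blocks left by deleting \(i\); these are nonzero
because \(\eta>0\). Integrate over \(R_n\), and then over the bad \(R_i\)
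one at a time, using Lemma~\ref{lem:side}. What remains is a product of
determinants of blocks of good sites.

In a good row, the modulus of the diagonal entry exceeds the sum of the
off-diagonal entries by at least
\[
 d(\alpha|z|-\varepsilon')-6\sqrt d\geq d\alpha(E_*+\varepsilon/2).
\]
The determinant of a diagonally dominant matrix is at least the product of
these margins in modulus. Now integrate over the \(\gamma_i^\pm\). Each good
site contributes at most
\[
 \lambda_{\mathrm{good}}=(\E\gamma^{s/2})^2\,
 \bigl(d\alpha(E_*+\varepsilon/2)\bigr)^{-s}.
\]
Each bad site contributes at most
\(\lambda_{\mathrm{bad}}=C(\log d)^2d^{-4/5-s/2}\). Here we use the third
bound of Lemma~\ref{lem:side} when \(R_i\) is atypical, and the second bound
with the Gamma tail when \(\gamma_i^\pm>\sqrt d\). As \(d\to\infty\),
\[
 K\lambda_{\mathrm{good}}\to\frac{E_*}{E_*+\varepsilon/2},\qquad
 K\lambda_{\mathrm{bad}}\to0 .
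\]
Sum over the sets of bad sites. For large \(d\), uniformly in \(\eta\) and
in the input,
\[
 K^n\E|\Phi_n'(b_{n+1})|^{s/2}\leq C_d\lambda^n,\qquad
 \lambda=K(\lambda_{\mathrm{good}}+\lambda_{\mathrm{bad}})<1 .
\]

Finally, iterate \eqref{eq:imag}. With \(|x|\) the generation of \(x\),
\[
 \Imag\beta=\eta\sum_{|x|<n}|\Phi_x'(\beta_x)|(1+|F_x|^2)
 +\sum_{|x|=n}|\Phi_x'(\beta_x)|\Imag\beta_x .
\]
Take moments of order \(s/2\), condition on \(\beta_x\) in each term, use
\eqref{eq:kappa}, and let \(n\to\infty\). We obtain
\(\E(\Imag\beta)^{s/2}\leq C_d\,\eta^{s/2}\). Fatou's lemma and
Proposition~\ref{prop:criteria}(ii) complete the proof.
\end{proof}

\section{Conclusions and further directions}\label{sec:conclusion}

The Dirichlet operator and its quantum walk have extended and localized
states at every degree and every disorder strength. At high degree and fixed
\(\alpha\), the two phases fill the spectrum apart from vanishing windows
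around \(\pm E_*(\alpha)\). The extended states near zero do not depend on
the Dirichlet structure: they exist for every nonvanishing independent,
identically distributed hopping.

Two questions are not settled here. At fixed \(d\), we have not shown that
\(\cA\) is a single interval, or that all the singular spectrum is pure
point. We have also not treated the critical regime \(d\alpha^2\to\tau\) of
\cite{NS}. There the limiting Poisson tree has infinite degree, and the
linearized recursion of Section~\ref{sec:ac} would have to be studied on a
weighted space.

\end{document}
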